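\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\gl}{\operatorname{GL}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}

\begin{document}

\title[Class group twists on $\gl(3)$]
{On the central values of $\gl(3)$ $L$-functions twisted by class group characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the mean of $L(1/2,\pi_K\otimes\chi)$ over the class group characters $\chi$ of an imaginary quadratic field $K$, where $\pi$ is a cuspidal representation of $\gl(3)$ over $\Q$. For self-dual $\pi$, we prove an asymptotic formula for this mean for almost all $K$ unramified at a fixed finite set of primes. It follows that almost all such $K$, and almost all $K$ of prime discriminant, have a character with non-zero central value. For every other $\pi$, we obtain such a character for a positive proportion of $K$. The results are unconditional.
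\end{abstract}

\maketitle

\section{Introduction}

Let $\pi$ be a unitary cuspidal automorphic representation of $\gl(3)$ over $\Q$, with conductor $q$ and central character $\omega$ of finite order. Let $\cD$ be the set of positive squarefree integers $D\equiv3\bmod4$ prime to $3q$, and put $\cD(Y)=\cD\cap(Y,2Y]$. For $D\in\cD$, we write $K=\Q(\sqrt{-D})$, $h_K$ for its class number and $\pi_K$ for the base change of $\pi$. The subject of this paper is the mean value
\begin{equation}\label{mean}
\cM(D)=\frac1{h_K}\sum_{\chi}L(1/2,\pi_K\otimes\chi),
\end{equation}
where $\chi$ runs through the characters of the class group of $K$. The problem is to evaluate $\cM(D)$, and in particular to decide whether some term is non-zero.

We recall what is known in lower rank. For $\gl(1)$, moments over the class group were studied by Duke, Friedlander and Iwaniec \cite{dfi}, and non-vanishing by Blomer \cite{blomer}. For $\gl(2)$, Michel and Venkatesh \cite{mv} proved non-vanishing by the equidistribution of Heegner points. Templier \cite{templier} evaluated the first moment by estimating sums of Hecke eigenvalues over quadratic polynomials. These methods rest on period formulas or on forms of half-integral weight.

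For $\gl(3)$, non-vanishing is known for twists by Dirichlet characters \cite{luo}, and the mean over quadratic twists was treated in \cite{bfh}. The family in \eqref{mean} is much thinner, having about $D^{1/2}$ members of conductor $q^2D^3$. A preprint of Van Order \cite{vo} announces estimates and non-vanishing results for class group and ring class twists on $\gl(n)$ by a different method. We have not verified those results and do not use them.

Our main result concerns self-dual representations, such as the symmetric square of an elliptic curve without complex multiplication. In this case we put $\kappa=\operatorname{Res}_{w=1}L(w,\sym^2\pi)\ne0$.

\begin{thm}\label{main1}
Suppose that $\pi$ is self-dual. Then
\begin{equation}\label{ms}
\sum_{D\in\cD(Y)}\Big|\cM(D)-\frac32\,\kappa\,J_D(1)\log D\Big|^2\ll Y.
\end{equation}
For any $\ep>0$, all but $O(Y(\log Y)^{-2+\ep})$ elements $D\in\cD(Y)$ satisfy
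\[
\cM(D)=\frac32\,\kappa\,J_D(1)\log D\;\big(1+O((\log Y)^{-\ep/4})\big)
\]
and have a character $\chi$ with $\chi^2\ne1$ and $L(1/2,\pi_K\otimes\chi)\ne0$. In particular, this holds for almost all primes $D\equiv3\bmod4$.
\end{thm}

The Euler product $J_D(w)$ is given in Definition \ref{defJ}. Up to an absolutely convergent factor, it is the $L$-function of $\wedge^2\pi$ twisted by the quadratic character of $K$. For the remaining representations the factor $\log D$ is absent, and we prove the following.

\begin{thm}\label{main2}
Suppose that $\pi$ is not self-dual. Then $\sum_{D\in\cD(Y)}|\cM(D)|^2\ll Y$. For large $Y$, there are $\gg Y$ elements $D\in\cD(Y)$ which have a character $\chi$ with $\chi^2\ne1$ and $L(1/2,\pi_K\otimes\chi)\ne0$.
\end{thm}

Thus the problem is settled for almost all $D\in\cD$ when $\pi$ is self-dual. We do not obtain a result for every large $D$, nor density one in Theorem \ref{main2}.

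Averaging over $\chi$ leaves sums of the coefficients of $\pi$ at $(x^2+Dy^2)/4$. Since $D$ is squarefree, the single integer $h=Dy^2$ determines both $D$ and $y$. We may therefore let $h$ run through all integers and apply Parseval's identity. This use of the circle method goes back to Davenport and Heilbronn \cite{dh}. For $\gl(3)$ it gives exactly the size of a bounded main term, so the estimates must be made without losing powers of $\log Y$. The strategy of beating a logarithmic main term by a sharp borderline estimate is that of Soundararajan and Young \cite{sy} and of Li \cite{li}.

In Section \ref{sec:afe}, we split $\cM(D)$ into the terms with $y=0$ and those with $y\ne0$. In Section \ref{sec:exp}, we prove the mean value estimates for exponential sums. In Section \ref{sec:off}, we apply them to the terms with $y\ne0$, in mean square in \S\ref{ss:ms} and in the mean in \S\ref{ss:av}. In Section \ref{sec:diag}, we evaluate the terms with $y=0$ and finish the proofs.

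We put $e(x)=e^{2\pi ix}$ and $\eta_D=(\frac{-D}{\cdot})$. The symbols $\varphi$ and $\tau$ denote Euler's function and the divisor function. A star on a sum restricts it to primitive characters or to reduced residues. Implied constants may depend on $\pi$, on $\ep$, and on any modulus or weight function declared to be fixed.

\section{The approximate functional equation}\label{sec:afe}

\subsection{The coefficients}
Write
\[
L(s,\pi)=\sum_n\lambda(n)n^{-s}=\prod_p\prod_{i=1}^3(1-\alpha_i(p)p^{-s})^{-1}
\]
and put $\vt=5/14$. By \cite{bb} and the classification of generic unitary representations, the parameters can be ordered so that
\begin{equation}\label{ram}
|\alpha_1(p)|\le p^{\vt},\qquad|\alpha_2(p)|,|\alpha_3(p)|\le1,
\end{equation}
and the archimedean factor has no pole in $\Re(s)>\vt$. The same holds for all twists of $\pi$ by Dirichlet characters. Put $\alpha_p=\max(1,|\alpha_1(p)|)$. Since $\alpha_p\le|\lambda(p)|+2$, Rankin--Selberg theory gives
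\begin{equation}\label{rs}
\sum_{n\le x}|\lambda(n)|^2\ll x,\qquad\sum_p\alpha_p^2\,p^{-1-\ep}<\infty.
\end{equation}

Let $A(m,n)$ be the multiplicative function for which $A(p^a,p^b)$ is the Schur polynomial $s_{(a+b,a,0)}$ in the $\alpha_i(p)$. This is a sum of at most $(a+b+1)^3$ monomials, each of degree at most $a+b$ in $\alpha_1(p)$. Hence
\begin{equation}\label{schur}
|A(p^a,p^b)|\le(a+b+1)^3p^{(a+b)\vt}.
\end{equation}

\begin{lem}\label{euler}
Let $m,d,k\ge1$, and let $\psi$ be a primitive Dirichlet character. Then
\[
\sum_{(n,k)=1}A(m,dn)\psi(n)n^{-s}=L(s,\pi\otimes\psi)\sum_j\gamma_\psi(j)j^{-s},
\]
where $\sum_j\sup_\psi|\gamma_\psi(j)|\,j^{-1/2}\ll(md)^{\vt+\ep}k^\ep$.
\end{lem}
\begin{proof}
The left side has the same Euler factor as $L(s,\pi\otimes\psi)$ at each $p\nmid mdkq$. Let $p\mid mdkq$, $p^a\|m$ and $p^b\|d$. As a power series in $z=p^{-s}$, the quotient of the two factors is majorized by
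\[
(1+p^\vt z)^3\sum_{i\ge0}|A(p^a,p^{b+i})|z^i.
\]
By \eqref{schur}, this is $O((a+b+1)^3p^{(a+b)\vt})$ at $z=p^{-1/2}$. Multiplying over $p$ gives the lemma.
\end{proof}

\subsection{Averaging over the class group}
Let $D\in\cD$. The representation $\pi_K$ is cuspidal by \cite{ac}, because $\pi$ and $\pi\otimes\eta_D$ have different central characters. Put $\lambda_\chi(n)=\sum_{N\mathfrak a=n}\chi(\mathfrak a)$, which is real. The two local parameters $\beta_1,\beta_2$ of $\sum\lambda_\chi(n)n^{-s}$ at $p$ have product $\eta_D(p)$. At each prime either $\pi$ or $K$ is unramified, so the parameters of $L(s,\pi_K\otimes\chi)$ are the $\alpha_i\beta_j$. Cauchy's identity gives
\begin{equation}\label{series}
L(s,\pi_K\otimes\chi)=\sum_{m,n}\frac{A(m,n)\eta_D(m)\lambda_\chi(n)}{(m^2n)^s}.
\end{equation}

This function has conductor $q^2D^3$, and its gamma factor $\gamma(s)$ depends only on $\pi$. The conductor $(q)$ of $\pi_K$ and the different of $K$ are principal ideals. Hence the root number is independent of $\chi$, and is the product of the root numbers of $\pi$ and $\pi\otimes\eta_D$. Let $\epsilon_D$ be this number multiplied by $\overline{\gamma(1/2)}/\gamma(1/2)$. The formula for twists of coprime conductor \cite[Proposition 4.1]{br} shows that
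\begin{equation}\label{root}
\epsilon_D=\epsilon_\pi\,\omega(D)\eta_D(q),\qquad|\epsilon_\pi|=1,
\end{equation}
where $\omega$ is viewed as a Dirichlet character and $\epsilon_\pi$ depends only on $\pi$. A self-dual cuspidal representation of $\gl(3)$ is orthogonal and so has root number $1$ \cite[Theorem 1.5.3]{arthur}. Thus $\epsilon_D=1$ if $\pi$ is self-dual.

Put
\[
g(s)=\frac{\gamma(1/2+s)}{\gamma(1/2)}e^{s^2},\qquad V(x)=\frac1{2\pi i}\int_{(1)}g(s)x^{-s}\frac{ds}s.
\]
The function $g$ is holomorphic for $\Re(s)>-1/7$, and $x^jV^{(j)}(x)\ll_{j,B}(1+x)^{-B}$. We set $A(m,n)=0$ if $n\notin\Z$.

\begin{defn}
For any positive integer $D\equiv3\bmod4$, we define
\begin{align*}
\Delta(D)&=\sum_{m,k\ge1}\frac{A(m,k^2)\eta_D(m)}{mk}V\Big(\frac{m^2k^2}{qD^{3/2}}\Big),\\
E(D)&=\sum_{m,y\ge1}\ \sum_{\substack{x\in\Z\\ n=(x^2+Dy^2)/4}}\frac{A(m,n)\eta_D(m)}{m\sqrt n}V\Big(\frac{m^2n}{qD^{3/2}}\Big).
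\end{align*}
\end{defn}

For $D\in\cD$ the units of $K$ are $\pm1$. So the mean of $\lambda_\chi(n)$ over $\chi$ is half the number of integer solutions of $x^2+Dy^2=4n$. The approximate functional equation \cite[Theorem 5.3]{ik} for \eqref{series} now gives the following.

\begin{prop}\label{afe}
For $D\in\cD$, we have
\[
\cM(D)=\Delta(D)+E(D)+\epsilon_D\big(\overline{\Delta(D)}+\overline{E(D)}\big).
\]
\end{prop}

\section{Mean values of exponential sums}\label{sec:exp}

In this section, $U$ is a smooth function supported on $[1/2,2]$ with $|U^{(j)}|\le1$ for $0\le j\le10$, and $Q,T\ge1$. The estimates are uniform in $U$.

\subsection{Multiplicative twists}
Write $L(s,\pi\otimes\psi)=\sum c_\psi(n)n^{-s}$. For a family of functions $F_\psi(t)$, we put
\[
\|F\|_{Q,T}^2=\sum_{f\le Q}\frac f{\varphi(f)}\sideset{}{^*}\sum_{\psi\bmod f}\int_{-T}^T|F_\psi(t)|^2\,dt.
\]
The large sieve combined with Gallagher's lemma \cite{gallagher} states that
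\[
\Big\|\sum_na_n\psi(n)n^{-it}\Big\|_{Q,T}^2\ll\sum_n(Q^2T+n)|a_n|^2.
\]
It follows that, whenever $|x_n|\le1$,
\begin{equation}\label{ls}
\Big\|\sum_{n\le Z}c_\psi(n)x_nn^{-it}\Big\|_{Q,T}^2\ll Z(Q^2T+Z).
\end{equation}
Indeed, write $n=n_0n_1$ with $(n_0,q)=1$ and $n_1\mid q^\infty$. Then $c_\psi(n_0)=\lambda(n_0)\psi(n_0)$ and $c_\psi(n_1)\ll n_1^{2/5}$. We use Minkowski's inequality in $n_1$ and \eqref{rs} in $n_0$, and note that $\sum_{n_1\mid q^\infty}n_1^{-1/10}$ converges.

\begin{lem}\label{mult}
For $N>0$, let $P_\psi(t)=\sum_nc_\psi(n)U(n/N)n^{-1/2-it}$. Then $\|P\|^2_{Q,T}\ll Q^2T^{3/2}$, uniformly in $N$.
\end{lem}
\begin{proof}
The bound can be summed over dyadic ranges, so we may restrict to $f\asymp Q$ and $1+|t|\asymp T$. If $N\le(QT)^{3/2}$, it follows from \eqref{ls}. Otherwise put $N^*=(QT)^3/N<(QT)^{3/2}$.

The functional equation reads $L(s,\pi\otimes\psi)=X_\psi(s)\sum_n\overline{c_\psi(n)}n^{s-1}$ for $\Re(s)<0$. The conductor of $\pi\otimes\psi$ is $\asymp f^3$. Hence $X_\psi$ is holomorphic and satisfies
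\[
X_\psi(s)\ll\big(f(1+|s|)\big)^{3/2-3\Re(s)}\qquad(-1/2\le\Re(s)\le3/5).
\]
With $\widetilde U$ the Mellin transform of $U$, we have
\[
P_\psi(t)=\frac1{2\pi i}\int_{(-1)}L(1/2+it+z,\pi\otimes\psi)\widetilde U(z)N^z\,dz.
\]
We insert the functional equation and divide the dual sum into ranges $Z/2<n\le Z$, $Z=1,2,4,\dots$. If $Z\le N^*$, we move the contour to $\Re(z)=1/10$. In either case the range contributes
\[
\ll\Big(\frac Z{N^*}\Big)^{\Re(z)}\int|\widetilde U(z)|(1+|z|)^3\Big|\sum_{Z/2<n\le Z}\frac{c_\psi(n)}{n^{1/2+it}}\Big(\frac nZ\Big)^{\bar z}\Big|\,|dz|.
\]
By \eqref{ls} and Minkowski's inequality, the norm of $P$ on the restricted range is
\[
\ll\sum_Z\min\big((Z/N^*)^{1/10},N^*/Z\big)(Q^2T+Z)^{1/2}\ll(Q^2T+N^*)^{1/2}.
\]
This proves the lemma.
\end{proof}

\begin{lem}\label{add}
Uniformly in $N>0$, we have
\[
\sum_{f\le Q}\frac f{\varphi(f)}\sideset{}{^*}\sum_{\psi\bmod f}\int_{|\beta|\le T/N}\Big|\sum_nc_\psi(n)U(n/N)e(\beta n)\Big|^2d\beta\ll Q^2T^{3/2}.
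\]
\end{lem}
\begin{proof}
Fix a smooth $U_1$ supported on $[1/4,4]$ and equal to $1$ on $[1/2,2]$. By Mellin inversion, the sum over $n$ equals
\[
\frac1{2\pi}\int P_\psi(t)R(\beta,t)\,dt,\qquad R(\beta,t)=\int_0^\infty U_1(u/N)e(\beta u)u^{-1/2+it}\,du.
\]
As a function of $\beta$, the part with $|t|\le100T$ is the Fourier transform of
\[
U_1(u/N)\,\frac1{2\pi}\int_{|t|\le100T}P_\psi(t)u^{-1/2+it}\,dt.
\]
Two applications of Plancherel's theorem bound its square integral by $O(\int_{|t|\le100T}|P_\psi|^2dt)$.

For $|t|>100T$ and $|\beta|\le T/N$, integration by parts gives $R(\beta,t)\ll N^{1/2}t^{-2}$. By Cauchy's inequality, the square integral of this part is $O(\int_{|t|>100T}|P_\psi|^2t^{-2}dt)$. We conclude by applying Lemma \ref{mult} to dyadic ranges of $t$.
\end{proof}

\subsection{Additive twists}
For $m,N\ge1$, we put
\[
a(n)=A(m,n)U(n/N),\qquad S(\alpha)=\sum_na(n)e(n\alpha).
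\]

\begin{prop}\label{major}
We have
\[
\sum_{r\le Q}\ \sideset{}{^*}\sum_{b\bmod r}\int_{|\beta|\le T/N}|S(b/r+\beta)|^2\,d\beta\ll m^{4/5}Q^2T^{3/2}.
\]
\end{prop}
\begin{proof}
Let $r=fk$, and let $\psi$ be primitive modulo $f$. We use the standard formula
\[
\sideset{}{^*}\sum_{b\bmod r}\bar\psi(b)e(bn/r)=G(\bar\psi)\sum_{d\mid(k,n)}d\,\mu(k/d)\bar\psi(k/d)\psi(n/d),
\]
where the Gauss sum satisfies $|G(\bar\psi)|^2=f$. By orthogonality of characters and $\varphi(fk)\ge\varphi(f)\varphi(k)$,
\[
\sideset{}{^*}\sum_{b\bmod r}|S(b/r+\beta)|^2\le\sum_{fk=r}\frac{\tau(k)}{\varphi(k)}\sum_{d\mid k}d^2\,\frac f{\varphi(f)}\sideset{}{^*}\sum_{\psi\bmod f}\Big|\sum_na(dn)\psi(n)e(\beta dn)\Big|^2.
\]
By Lemma \ref{euler}, the innermost sum is
\[
\sum_j\gamma_\psi(j)\sum_nc_\psi(n)U(djn/N)e(\beta djn).
\]
We use Minkowski's inequality in $j$, and then Lemma \ref{add} with $Q/k$, $N/dj$ and $dj\beta$ in place of $Q$, $N$ and $\beta$. The change of variable contributes $(dj)^{-1/2}$ to each norm. Since $\vt<2/5$, the left side of the proposition is
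\[
\ll\sum_{k\le Q}\frac{\tau(k)}{\varphi(k)}\sum_{d\mid k}d\,(md)^{4/5}\Big(\frac Qk\Big)^2T^{3/2}\ll m^{4/5}Q^2T^{3/2}\sum_kk^{-6/5+\ep}.
\]
The last series converges.
\end{proof}

\subsection{Sums over quadratic polynomials}
For $h\ge1$, let
\[
F(h)=F_{m,N,U}(h)=\sum_{x\in\Z}a\Big(\frac{x^2+h}4\Big).
\]

\begin{prop}\label{quad}
We have $\sum_{h\ge1}|F(h)|^2\ll m^{4/5}N^{3/2}$.
\end{prop}
\begin{proof}
Fix a real smooth function $U_2$ of compact support which equals $1$ on $[-3,3]$, and put $\Theta(\alpha)=\sum_xU_2(x/\sqrt N)e(\alpha x^2)$. For $h\ge1$, $F(h)$ is the $h$-th Fourier coefficient of $S(4\alpha)\overline{\Theta(\alpha)}$. Therefore
\begin{equation}\label{pars}
\sum_{h\ge1}|F(h)|^2\le\frac14\int_0^4|S(\alpha)\Theta(\alpha/4)|^2\,d\alpha.
\end{equation}
Write $\alpha=b/r+\beta$ with $(b,r)=1$, $r\le\sqrt N$ and $|\beta|\le1/(r\sqrt N)$. Then
\begin{equation}\label{weyl}
|\Theta(\alpha/4)|^2\ll\frac N{r(1+N|\beta|)}.
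\end{equation}
To see this, apply Poisson summation modulo $4r$. The Gauss sums are $O(\sqrt r)$, so
\[
\Theta(\alpha/4)\ll r^{-1/2}\sum_{k\in\Z}\Big|\int U_2(x/\sqrt N)\,e\Big(\frac{\beta x^2}4-\frac{kx}{4r}\Big)dx\Big|.
\]
Each integral is $O(\min(N,|\beta|^{-1})^{1/2})$ by the second derivative test. If $|k|$ exceeds a suitable constant, it is $O(r^2N^{-1/2}k^{-2})$ by integration by parts. Since $r^2N^{-1/2}\le r\le\min(N,|\beta|^{-1})^{1/2}$, we get \eqref{weyl}.

Now divide \eqref{pars} according to $r\asymp Q$ and $1+N|\beta|\asymp T$, where $Q$ and $T$ are powers of $2$ with $QT\ll\sqrt N$. By \eqref{weyl} and Proposition \ref{major}, the integral is
\[
\ll m^{4/5}\sum_{Q,T}NQT^{1/2}\ll m^{4/5}N^{3/2}\sum_TT^{-1/2}\ll m^{4/5}N^{3/2}.\qedhere
\]
\end{proof}

\section{Contribution from the terms with $y\ne0$}\label{sec:off}

We fix a smooth function $U_0$ supported on $[1/2,2]$ such that $\sum_NU_0(n/N)=1$ for $n\ge1$, where $N=1,2,4,\dots$.

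\subsection{The mean square}\label{ss:ms}

\begin{prop}\label{Ems}
We have
\[
\sum_{D\in\cD(Y)}|E(D)|^2\ll Y,\qquad\sum_{\substack{Y<D\le2Y\\ D\equiv3\bmod4}}|E(D)|^2\ll Y^{1+\ep}.
\]
\end{prop}
\begin{proof}
Insert the partition of unity in $E(D)$. Write $V$ as an integral on the line $\Re(s)=\sigma$, where $\sigma=1/4$ if $m^2N\le Y^{3/2}$ and $\sigma=1$ otherwise. With $U^s(u)=U_0(u)u^{-1/2-s}$, we obtain
\[
E(D)\ll\sum_{m,N}\frac1{m\sqrt N}\Big(\frac{Y^{3/2}}{m^2N}\Big)^\sigma\int_{(\sigma)}|g(s)|\,\Big|\sum_{y\le\sqrt{8N/Y}}F_{m,N,U^s}(Dy^2)\Big|\,|ds|.
\]
The map $(D,y)\mapsto Dy^2$ is injective for squarefree $D$. So Cauchy's inequality and Proposition \ref{quad} give
\[
\sum_{D\in\cD(Y)}\Big|\sum_yF_{m,N,U^s}(Dy^2)\Big|^2\ll(1+|s|)^{20}\,m^{4/5}N^2Y^{-1/2}.
\]
By Minkowski's inequality and the rapid decay of $g$,
\[
\Big(\sum_{D\in\cD(Y)}|E(D)|^2\Big)^{1/2}\ll\sum_{m,N}\frac{N^{1/2}}{m^{3/5}Y^{1/4}}\Big(\frac{Y^{3/2}}{m^2N}\Big)^\sigma\ll Y^{1/2}\sum_mm^{-8/5}.
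\]
This is the first estimate. Without the squarefree condition, each $h$ arises at most $\tau(h)\ll N^\ep$ times, and the same argument gives the second.
\end{proof}

\subsection{The mean in a progression}\label{ss:av}
The next proposition is needed only for Theorem \ref{main2}. We call a residue class $a\bmod M$ \emph{admissible} if $24q\mid M$, $(a,M)=1$ and $a\equiv3\bmod4$.

\begin{prop}\label{Eav}
Fix an admissible class $a\bmod M$ and a smooth function $W$ supported on $[1,2]$. Then
\[
\sum_{D\equiv a\bmod M}\mu^2(D)W(D/Y)E(D)\ll Y^{15/16+\ep}.
\]
\end{prop}
\begin{proof}
Let $\delta>0$ be small, and write $\mu^2(D)=\sum_{\ell^2\mid D}\mu(\ell)$. The terms with $\ell>Y^{1/8-\delta}$ involve $O(Y^{7/8+\delta})$ integers $D$. By Cauchy's inequality and Proposition \ref{Ems}, they contribute $O(Y^{15/16+\delta})$.

In the other terms we insert the partition of unity. Up to a negligible error, we may assume $m^2N\le Y^{3/2+\delta}$. Fix $\ell\le Y^{1/8-\delta}$, $m$, $N$ and $y\le\sqrt{8N/Y}$. Define $w(D)=\eta_D(m)$ if $D$ is an integer with $D\equiv a\bmod M$ and $\ell^2\mid D$, and $w(D)=0$ otherwise. We must estimate
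\[
\Sigma=\sum_n\frac{A(m,n)}{m\sqrt n}\sum_{x\in\Z}w(D)\Psi(n,x),
\]
where
\[
D=\frac{4n-x^2}{y^2},\qquad\Psi(n,x)=U_0\Big(\frac nN\Big)W\Big(\frac DY\Big)V\Big(\frac{m^2n}{qD^{3/2}}\Big).
\]

As a function of $x$, $w(D)$ has period $c=M\ell^2my^2$. Put $H=y^2Y/\sqrt N$. Then $\partial_x^j\Psi\ll_jH^{-j}$ and $c/H\ll Y^{-\delta}$. By Poisson summation, the sum over $x$ equals $\rho(n)I(n)/c$ up to a negligible error, where
\[
\rho(n)=\sum_{x\bmod c}w\Big(\frac{4n-x^2}{y^2}\Big),\qquad I(n)=\int\Psi(n,x)\,dx.
\]
We have $N^jI^{(j)}(n)\ll_jH$. If $y^2Y>N/2$, this follows by differentiating under the integral. Otherwise $4n-Dy^2\ge N$ on the support, and we first take $D$ as the variable of integration.

The function $\rho$ has period $c$. Counting the solutions of $x^2\equiv4n\bmod(\ell y)^2$ gives
\[
\rho(n)\ll m\,(n,c)^{1/2}c^\ep.
\]
Moreover, the substitution $x\mapsto ux$ shows that $\rho(u^2n)=\rho(n)$ if $(u,c)=1$ and $u\equiv1\bmod M$.

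Write $n=dn'$ with $d=(n,c)$, and expand $\rho(dn')$ in the characters $\psi$ modulo $c/d$. By the invariance just noted, $\psi$ occurs only if the conductor of $\psi^2$ divides $M$. There are $O(c^\ep)$ such characters. Each has conductor $O(\ell my)$ and coefficient $O(md^{1/2}c^\ep)$. Mellin inversion on $\Re(s)=1/2$, Lemma \ref{euler} and the convexity bound give
\[
\sum_{n'}\frac{A(m,dn')\psi(n')I(dn')}{\sqrt{dn'}}\ll Hd^{-1/2}(md)^\vt(\ell my)^{3/4}Y^\ep.
\]
Since $md\ll(\ell my)^2$ and $2\vt+3/4=41/28$, we get
\[
\Sigma\ll\frac{Y^{1+\ep}}{\sqrt N\,\ell^2m}(\ell my)^{41/28}.
\]
Here $my\ll Y^{1/4+\delta}$. The sum over $y$, $\ell$, $m$ and $N$ is therefore
\[
\ll Y^{1/2+41/112+13/224+O(\delta)+\ep}=Y^{207/224+O(\delta)+\ep}.
\]
As $207/224<15/16$ and $\delta$ is arbitrary, the proposition follows.
\end{proof}

\section{The main term}\label{sec:diag}

\subsection{Quadratic twists}
Put $\pi'=\widetilde\pi\otimes\omega$. At $p\nmid q$ its parameters are $\alpha_i\alpha_j$ $(i<j)$. Below, $d$ runs through $1$ and the fundamental discriminants prime to $2q$, and $\chi_d=(\frac d\cdot)$.

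\begin{lem}\label{hb}
For $\pi_1\in\{\pi,\pi'\}$ and $\sigma\in\{1/2,3/4\}$, we have
\[
\sum_{|d|\le Z}|L(\sigma+it,\pi_1\otimes\chi_d)|^2\ll(1+|t|)^2Z^\ep(Z+Z^{3-3\sigma}).
\]
\end{lem}
\begin{proof}
Heath-Brown's inequality \cite{hb} states that
\[
\sum_{|d|\le Z}\Big|\sum_{n\le N}a_n\chi_d(n)\Big|^2\ll(ZN)^\ep(Z+N)\sum_n|a_n|^2
\]
if $a_n$ is supported on odd squarefree integers. Let $\lambda_1(n)$ be the coefficients of $\pi_1$. Write $n=n_0k$, where $n_0$ is the product of the odd primes dividing $n$ exactly once. By \eqref{ram} and \eqref{rs}, the sum of $|\lambda_1(k)|k^{-1/2}$ over the possible $k\le N$ is $O(N^\ep)$. Hence, by Minkowski's inequality in $k$,
\[
\sum_{|d|\le Z}\Big|\sum_{n\le N}\lambda_1(n)x_n\chi_d(n)\Big|^2\ll(ZN)^\ep(Z+N)N\qquad(|x_n|\le1).
\]
For $|d|\asymp Z$, apply the approximate functional equation and separate the variables by Mellin inversion. This leaves dyadic sums of length $N\le(Z(1+|t|))^{3/2+\ep}$. Up to factors $(Z(1+|t|))^\ep$, each has weights $O(N^{-\sigma})$ and contributes $O(N^{1-2\sigma}(Z+N))$. The lemma follows.
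\end{proof}

\begin{lem}\label{genus}
For all but $O(Y^{7/8+\ep})$ elements $D\in\cD(Y)$, the characters with $\chi^2=1$ contribute at most $Y^{-1/8}$ in absolute value to $\cM(D)$.
\end{lem}
\begin{proof}
By genus theory, their central values are $L(1/2,\pi\otimes\chi_{d_1})L(1/2,\pi\otimes\chi_{d_2})$ with $d_1d_2=-D$. By Lemma \ref{hb} and Cauchy's inequality, the sum of their absolute values over $D\in\cD(Y)$ is $O(Y^{5/4+\ep})$. Siegel's bound $h_K\gg D^{1/2-\ep}$ finishes the proof.
\end{proof}

\subsection{Evaluation of $\Delta(D)$}
Let $e_1,e_2,e_3$ be the elementary symmetric functions of the $\alpha_i(p)$.

\begin{defn}\label{defJ}
With $z=p^{-w}$, we put
\begin{align*}
J_p(w,\pm1)&=1\pm e_2z\mp e_1e_3z^2-e_3^2z^3,\\
J_p(w,0)&=(1+e_2z)J_p(w,-1),
\end{align*}
and $J_D(w)=\prod_pJ_p(w,\eta_D(p))$. We also put
\[
L(w,\sym^2\pi)=\prod_p\prod_{i\le j}(1-\alpha_i\alpha_jz)^{-1}.
\]
\end{defn}

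Note that $J_p(w,-1)=\prod_{i<j}(1-\alpha_i\alpha_jz)$. For $\Re(w)>1/2$ we have
\begin{equation}\label{Jp}
J_p(w,\eta)=1+\eta e_2p^{-w}+O(\alpha_p^2\,p^{-2\Re(w)}).
\end{equation}
By \eqref{rs}, $J_D(w)$ continues holomorphically to this half-plane, and
\begin{equation}\label{JL}
J_D(w)\ll|L(w,\pi'\otimes\eta_D)|\qquad(\Re(w)\ge3/4).
\end{equation}

Apart from the factors at $p\mid q$, the function $L(w,\sym^2\pi)$ equals $L(w,\pi\times\pi)/L(w,\pi')$. This partial $L$-function has no poles outside $w=0,1$ \cite{takeda}. Being a quotient of functions of order one with functional equations, it has polynomial growth in vertical strips by the Phragm\'en--Lindel\"of principle. The factors at $p\mid q$ are bounded and non-zero for $\Re(w)\ge3/4>2\vt$. At $w=1$, the function $L(w,\sym^2\pi)$ has a simple pole if $\pi$ is self-dual. Otherwise it is finite there, and non-zero by \cite{shahidi}.

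\begin{prop}\label{diag}
We have
\[
\Delta(D)=\operatorname*{Res}_{s=0}\,L(1+2s,\sym^2\pi)J_D(1+2s)\frac{g(s)(qD^{3/2})^s}s+\Delta_1(D),
\]
where $\sum_{D\in\cD(Y)}|\Delta_1(D)|^2\ll Y^{5/8+\ep}$.
\end{prop}
\begin{proof}
Put $h_b=\lambda(p^b)$, and let $h_a^*$ be the complete symmetric polynomials in the $\alpha_i\alpha_j$ $(i<j)$. Pieri's rule gives $A(p^a,p^b)=h_a^*h_b-e_3h_{a-1}^*h_{b-1}$. Also
\[
\sum_bh_{2b}z^b=\frac{1+e_2z}{\prod_i(1-\alpha_i^2z)},\qquad\sum_bh_{2b-1}z^b=\frac{e_1z+e_3z^2}{\prod_i(1-\alpha_i^2z)}.
\]
For $\eta=0,\pm1$, we deduce that
\begin{equation}\label{local}
\begin{split}
\sum_{a,b}A(p^a,p^{2b})\eta^az^{a+b}
&=\frac{1+e_2z-\eta e_3z^2(e_1+e_3z)}{\prod_i(1-\alpha_i^2z)\prod_{i<j}(1-\eta\alpha_i\alpha_jz)}\\
&=\frac{J_p(w,\eta)}{\prod_{i\le j}(1-\alpha_i\alpha_jz)}.
\end{split}
\end{equation}
So $\Delta(D)$ is $(2\pi i)^{-1}$ times the integral over $\Re(s)=1$ of the function in the proposition. We move the contour to $\Re(s)=-1/8$ and apply \eqref{JL} and Lemma \ref{hb}.
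\end{proof}

\subsection{The distribution of $J_D(1)$}
We use the usual random model for quadratic characters, as in \cite{gs}. Fix an admissible class $a\bmod M$. For $p\mid M$, put $\xi_p=\eta_a(p)$. For $p\nmid M$, let the $\xi_p$ be independent, equal to $0$ with probability $1/(p+1)$ and otherwise to $\pm1$ with equal probability. We define
\[
C(a)=\prod_p\E\,J_p(1,\xi_p).
\]
This product converges absolutely by \eqref{Jp}.

\begin{prop}\label{dist}
\begin{enumerate}
\item We have $\sum_{D\in\cD(Y)}(|J_D(1)|^2+|J_D'(1)|^2)\ll Y$.
\item Let $W\ge0$ be a fixed non-zero smooth function supported on $[1,2]$. The mean of $J_D(1)$ over $D\equiv a\bmod M$, with weight $\mu^2(D)W(D/Y)$, tends to $C(a)$ as $Y\to\infty$.
\item If $\pi$ is self-dual, then $|J_D(1)|\ge(\log Y)^{-\ep}$ for all but $O(Y(\log Y)^{-2})$ elements $D\in\cD(Y)$.
\end{enumerate}
\end{prop}
\begin{proof}
It suffices to work in one admissible class. Let $J(w)=\prod_pJ_p(w,\xi_p)$. By \eqref{Jp}, both $\E J_p$ and $\E|J_p|^{2k}$ are $1+O_k(\alpha_p^2p^{-3/2})$ for $\Re(w)\ge3/4$. Thus, for each $k$, the product converges in $L^{2k}$ to a bounded holomorphic function on this half-plane.

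Fix a smooth function $v$ on $[0,\infty)$ which equals $1$ near $0$ and vanishes beyond $1$. Put $Z=Y^\delta$ with $\delta>0$ small. For a Dirichlet series $G(w)=\sum b_nn^{-w}$, write $G^Z(w)=\sum b_nn^{-w}v(n/Z)$. Let $|w-1|\le1/8$. We use Mellin inversion and move to the line where the argument has real part $3/4$. This gives $J^Z(w)-J(w)=O_k(Z^{-1/8})$ in $L^{2k}$. By \eqref{JL} and Lemma \ref{hb}, it also gives
\begin{equation}\label{trunc}
\sum_{D\in\cD(Y)}|J_D^Z(w)-J_D(w)|^2\ll Y^{1-\delta/5}.
\end{equation}

The $n$-th coefficient of $J_D$ is at most a fixed power of $n$, and depends only on $\eta_D(p)$ for $p\mid n$. We count squarefree integers in residue classes with error $O(Y^{1/2})$. This shows that the mean over $D$ of any fixed monomial in $J_D^Z(w)$ and its conjugate equals its expectation in the model, up to $O(Z^BY^{-1/2})$. Here $B$ depends only on the degree, and the mean may be sharp or weighted by $W$. For small $\delta$, we obtain (2) and the bound $\sum_D|J_D(w)|^2\ll Y$. Cauchy's integral formula then gives (1).

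For (3), we first check that no local factor vanishes at $w=1$. For $\eta=-1$, this follows from \eqref{ram}. For $\eta=0$, we have $p\ge5$ and $|e_2|\le2p^\vt+1<p$. For $\eta=1$, the series \eqref{local} equals $\sum_k\lambda(p^k)^2z^k$ by Pieri's rule. This is positive at $z=1/p$, because $\lambda$ is real.

We may therefore discard finitely many Euler factors, and assume that $|J_p(w,\eta)-1|\le1/2$ for $\Re(w)\ge3/4$. The bounds \eqref{JL} and \eqref{trunc} remain valid. The statements about the model and the comparison of moments now apply to $1/J$ as well. Put $B_D=(1/J_D)^Z(1)$. Given $k$, we obtain for small $\delta$
\[
\sum_{D\in\cD(Y)}|B_D|^{2k}\ll Y,\qquad\sum_{D\in\cD(Y)}|B_DJ_D^Z(1)-1|^2\ll Y^{1-\delta/5}.
\]
Take $\Lambda=(\log Y)^{\ep/2}$ and $k\ge2/\ep$. Outside a set of $O(Y(\log Y)^{-2})$ elements, we have
\[
|B_D|\le\Lambda,\qquad|B_DJ_D^Z(1)-1|\le\tfrac14,\qquad|J_D^Z(1)-J_D(1)|\le\tfrac1{4\Lambda}.
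\]
These imply $|J_D(1)|\ge1/(2\Lambda)$, which proves (3).
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{main1}]
The residue in Proposition \ref{diag} is
\[
\tfrac34\kappa J_D(1)\log D+O(|J_D(1)|+|J_D'(1)|).
\]
Both $\kappa$ and $J_D(1)$ are real, and $\epsilon_D=1$. Hence \eqref{ms} follows from Propositions \ref{afe}, \ref{Ems}, \ref{diag} and \ref{dist} (1).

By \eqref{ms}, the difference between $\cM(D)$ and its main term exceeds $(\log Y)^{1-\ep/2}$ for only $O(Y(\log Y)^{-2+\ep})$ elements $D$. By Proposition \ref{dist} (3), the main term is $\gg(\log Y)^{1-\ep/4}$ in absolute value outside a smaller set. This proves the asymptotic formula. By Lemma \ref{genus}, some character with $\chi^2\ne1$ must contribute, apart from a negligible set of $D$.

Finally, $\cD(Y)$ contains $\gg Y/\log Y$ primes. Taking $\ep<1$ gives the last assertion.
\end{proof}

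\begin{proof}[Proof of Theorem \ref{main2}]
The residue in Proposition \ref{diag} is now $L_1J_D(1)$, where $L_1=L(1,\sym^2\pi)\ne0$. The bound $\sum|\cM(D)|^2\ll Y$ follows as above.

By \eqref{root}, $\epsilon_D$ has a constant value $\epsilon_a$ on each admissible class. By Propositions \ref{afe}, \ref{Eav}, \ref{diag} and \ref{dist} (2), the weighted mean of $\cM(D)$ on the class tends to
\begin{equation}\label{limit}
L_1C(a)+\epsilon_a\overline{L_1C(a)}.
\end{equation}
We claim that this is non-zero for some class. Take $M$ divisible by $24q$ and by all primes up to a large bound. Choose $a$ with $\eta_a(p)=-1$ for all $p\mid M$. Then $C(a)\ne0$.

Suppose that $\omega^2\ne1$. Choose $u$ prime to $M$ with $\omega(u)^2\ne1$. Replacing $a$ by $au^2$ preserves $C(a)$ and changes $\epsilon_a$. So \eqref{limit} is non-zero for one of the two classes.

Suppose that $\omega^2=1$. At unramified primes we have $e_3=\pm1$ and $e_2=\bar e_1e_3$. Since $\pi$ is not self-dual, strong multiplicity one gives a prime $p\nmid6q$ at which $e_1$ is not real. We may assume $p\mid M$. Change $a$ only at $p$, to a class $a'$ with $\eta_{a'}(p)=1$. Then $\epsilon_{a'}=\epsilon_a$ and
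\[
\frac{C(a')}{C(a)}=\frac{1-p^{-3}+\nu}{1-p^{-3}-\nu},\qquad\nu=e_3(\bar e_1p^{-1}-e_1p^{-2}).
\]
Since $\nu$ is not real, neither is this quotient. It would be real if \eqref{limit} vanished for both $a$ and $a'$. This proves the claim.

Hence $\sum_{D\in\cD(Y)}|\cM(D)|\gg Y$. By the mean square bound and Cauchy's inequality, $|\cM(D)|\gg1$ for $\gg Y$ elements $D\in\cD(Y)$. Lemma \ref{genus} completes the proof.
\end{proof}

\end{document}
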